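\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newenvironment{pf}{\begin{proof}}{\end{proof}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\Gr}{\operatorname{Gr}}

\title{Linear Syzygies, Barth's Theorem and Dual Defect Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Barth's theorem restricts the cohomology of a smooth $n$-fold in $\CP^N$ when $N<2n$. We extend it to the range $N<(p+2)n$ for varieties whose syzygies are linear for $p$ steps. For varieties cut out by quadrics we show that the rational cohomology agrees with that of $\CP^N$ in a range determined by $3n-N$ and a refinement of the dual defect. Both results are sharp. As an application we determine the possible Betti numbers of dual defect varieties with $b_2=1$ and small codimension that are cut out by quadrics.
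\end{abstract}

\section{Introduction}

In this paper we will obtain restrictions on the cohomology of a smooth complex variety $X\subset\CP^N$ of dimension $n$ which hold well beyond the classical range $N<2n$. The question arises in the study of dual varieties. The hyperplanes tangent to $X$ form a subvariety $X^*$ of the dual projective space, and the integer $\df(X)=\operatorname{codim}X^*-1$ is called the dual defect. When it is positive, $X$ is said to be a dual defect variety.

For toric varieties the dual defect is now well understood. Di Rocco \cite{dirocco} treated the smooth case. Curran and Cattani \cite{cc} classified the examples of codimension at most four by means of the \emph{homogeneous} subconfigurations of a Gale dual, that is, the sets of vectors adding up to zero. Furukawa and Ito \cite{fi} gave a description in every codimension. The corresponding problem for arbitrary smooth varieties, studied by Ein \cite{ein1,ein2}, is still open. A basic tool in small codimension is the theorem of Barth and Larsen \cite{barth,larsen}, according to which $H^j(\CP^N)\to H^j(X)$ is an isomorphism for $j\le 2n-N$. It is used, for instance, by Fedorov \cite{fedorov}, who has recently shown that a nonlinear $X$ has $\df(X)=0$ whenever $2n-N\ge 6$.

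Barth's theorem says nothing once $N\ge 2n$. Since every smooth $n$-fold embeds in $\CP^{2n+1}$, any substantial extension needs a hypothesis on the embedding. We show that the linearity of syzygies is such a hypothesis. Let $M$ be the rational cohomology of the punctured cone over $X$; in degrees up to $n$ this is the primitive cohomology of $X$. In Theorem~\ref{main} we prove that if $X$ has property $N_{2,p}$, in particular if it has Green's property $N_p$, then
\[
\Lambda^{p+2}M \ \hbox{ vanishes in all degrees less than }\ (p+2)(n+1)-(N+1).
\]
The case $p=0$, in which nothing is assumed, is Barth's theorem. The case $p=1$ applies to every variety cut out by quadrics, and the bound is attained by Segre varieties, by Grassmannians of lines, and by the exceptional varieties of types $E_6$ and $E_7$. It follows, for example, that an irregular variety with property $N_{2,p}$ has $N\ge(p+2)n$. Ionescu and Russo \cite{ir} proved Hartshorne's conjecture for varieties defined by quadrics, which concerns the range $N<3n/2$. We know of no earlier theorem of Barth type for this class of varieties with $N>2n$.

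The proof starts from the argument of Deligne and of Fulton and Lazarsfeld \cite{fl}, in which Barth's theorem is deduced from a Lefschetz theorem on the join of two copies of $X$. With $r$ copies, the role of the diagonal is taken by the space of homogeneous configurations of $r$ vectors on the cone over $X$. This space is complicated, but we prove in Theorem~\ref{acyclic} that the sign representation does not occur in its cohomology with compact supports when $r\le p+2$. Here we use the classification of small algebraic sets by Eisenbud, Green, Hulek, and Popescu \cite{small}.

In \S5 we return to dual varieties. Let $\df^+(X)\ge\df(X)$ be the defect of semismallness of the conormal map. In Theorem~\ref{second} we show that if $X$ is cut out by quadrics, then the full conclusion of Barth's theorem holds for
\[
2j\ \le\ 3n-N-\max(\df^+(X),1).
\]
This range is exact for $\CP^1\times\CP^{n-1}$, $\Gr(2,5)$ and the spinor tenfold, which are the classical dual defect varieties. Finally, in Theorem~\ref{betti} we find the Betti numbers of the dual defect varieties with $b_2=1$ and $N\le 2n+\df(X)+1$ that are cut out by quadrics. This falls short of a classification of those varieties, which we have not been able to obtain.

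\section{Preliminaries}

We first fix the notation. All cohomology has rational coefficients, and $X\subsetneq\CP^N=\CP(V)$ is a smooth irreducible variety of dimension $n\ge1$. The affine cone over an algebraic set $Y\subset \CP(V)$ is denoted by $\hat Y\subset V$, and brackets $\langle\ \rangle$ denote linear span. We set
\[
L:=\hat X\setminus\{0\},\qquad M:=H^*(L),\qquad M^+:=\bigoplus_{j>0}M^j .
\]
By the Gysin sequence and the hard Lefschetz theorem,
\begin{equation}\label{primitive}
M^j\ \cong\ H^j(X)/h\cdot H^{j-2}(X)\qquad\hbox{for } j\le n,
\end{equation}
where $h$ is the hyperplane class. Since $L$ is the product of a compact manifold with $\R$, we have $H_c^{j+1}(L)\cong M^j$, and the cup product on $H^*_c(L)$ is zero.

If the symmetric group $S_r$ acts on a vector space $E$, we write $E^{\sgn}$ for the part on which it acts by the sign character. For a graded space $E$ we put $\Lambda^rE:=(E^{\otimes r})^{\sgn}$, where $S_r$ acts with the Koszul signs. Thus $\Lambda^r$ is an exterior power on classes of even degree and a symmetric power on classes of odd degree. As $M=\Q\oplus M^+$, the graded space $\Lambda^rM$ contains a copy of $\Lambda^{r-1}M^+$.

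A finite scheme in projective space is \emph{linearly independent} if its length is one more than the dimension of its span. An algebraic set is \emph{small} if all of its finite linear sections are linearly independent. We will need the following classification.

\begin{thm}[{\cite[Theorems 0.1 and 0.4]{small}}]\label{eghp}
An algebraic set is small if and only if it is a union $Y_1\cup\dots\cup Y_l$ of varieties of minimal degree in their spans such that
\[
(Y_1\cup\dots\cup Y_i)\cap Y_{i+1}=\langle Y_1\cup\dots\cup Y_i\rangle\cap\langle Y_{i+1}\rangle\qquad(1\le i<l).
\]
A variety of minimal degree is a linear space, a smooth quadric, a smooth rational normal scroll, the Veronese surface in $\CP^5$, or a cone over one of these.
\end{thm}

\begin{defn}
We will say that $X$ is \emph{$p$-small} if the algebraic set $X\cap\Pi$ is small for every linear subspace $\Pi\subset\CP^N$ of dimension at most $p$.
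\end{defn}

Every $X$ is $0$-small, and $X$ is $1$-small if it is cut out set-theoretically by quadrics. Recall that $X$ has property $N_{2,p}$, $p\geq 1$, if its ideal is generated by quadrics and the first $p-1$ matrices of syzygies are linear. In that case every finite scheme $X\cap\Pi$ with $\dim\Pi\le p$ is linearly independent \cite[Theorem 1.1]{restricting}, and hence so are its subschemes. Therefore \emph{a variety with property $N_{2,p}$ is $p$-small}.

Let $\sigma\colon V^s\to V$ be the sum. For a locally closed cone $C\subset V$ and a vector $z\in V$ we set
\[
B_s(C,z):=\{(b_1,\dots,b_s)\in C^s:\ b_1+\dots+b_s=z\},\qquad B_s:=B_s(L,0).
\]
In the language of \cite{cc}, $B_s$ is the space of homogeneous configurations of $s$ non-zero vectors in $\hat X$.

It is convenient to let $z$ vary. By a \emph{complex} on $V$ we mean a bounded constructible complex of sheaves of $\Q$-vector spaces whose cohomology sheaves are locally constant on the orbits of $\C^*$. We write $\Q_C$ for the constant sheaf on $C$, extended by zero. Given complexes $F$ and $F'$, put
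\[
F*F':=R\sigma_!(F\boxtimes F'),\qquad \Alt^sF:=\bigl(R\sigma_!\,F^{\boxtimes s}\bigr)^{\sgn},
\]
with $\Alt^0F=\Q_{\{0\}}$. By base change, the stalk $(\Alt^s\Q_C)_z$ has cohomology $H^*_c(B_s(C,z))^{\sgn}$. If $U\subset V$ is a linear subspace and $z\in U$, then $B_s(U,z)$ is a complex affine space, and $S_s$ acts trivially on its cohomology with compact supports. Hence
\begin{equation}\label{linear}
\Alt^s\Q_U=0\qquad\hbox{for } s\ge2.
\end{equation}

A distinguished triangle $F'\to F\to F''$ may be represented by a short exact sequence of complexes. This gives an $S_s$-invariant filtration of $F^{\boxtimes s}$, whose quotients are induced from the subgroups $S_a\times S_{s-a}$. Taking sign parts we find that
\begin{equation}\label{binomial}
\Alt^sF\ \hbox{ is an iterated extension of the }\ \Alt^aF'*\Alt^{s-a}F'',\quad 0\le a\le s.
\end{equation}

\begin{lem}\label{fourier}
Let $F$ be a complex on $V$. Suppose that, for every $\xi\in V^*$, the space
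\[
F^\wedge_\xi:=H^*_c\bigl(\{v\in V:\operatorname{Re}\xi(v)\le0\},F\bigr)
\]
lies in even degrees and has total dimension less than $s$. Then $\Alt^sF=0$.
\end{lem}

\begin{pf}
The spaces $F^\wedge_\xi$ are the stalks of the Fourier--Sato transform of $F$. By \cite[Propositions 3.7.14 and 3.7.15]{ks} we have
$(R\sigma_!F^{\boxtimes s})^\wedge_\xi\cong(F^\wedge_\xi)^{\otimes s}$.
This isomorphism is the restriction from $\{\sum_i\operatorname{Re}\xi(b_i)\le0\}$ to the set where all $\operatorname{Re}\xi(b_i)\le0$, so it commutes with $S_s$. Thus $(\Alt^sF)^\wedge_\xi=\Lambda^s(F^\wedge_\xi)=0$ for every $\xi$. The transform is an equivalence of categories \cite[Theorem 3.7.9]{ks}, and the result follows.
\end{pf}

\section{Homogeneous Configurations and Small Sets}

In this section we show that homogeneous configurations on a $p$-small variety carry no alternating cohomology.

\begin{thm}\label{acyclic}
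If $X$ is $p$-small, then $H^*_c(B_s)^{\sgn}=0$ for $1\le s\le p+2$.
\end{thm}

For $s=2$ the reason is simple: $B_2\cong L$, and the transposition acts by $-1$, which belongs to the connected group $\C^*$. In general we will reduce the statement to small algebraic sets, for which we prove a stronger property suited to induction.

\begin{defn}
A closed cone $C\subset V$ is called \emph{acyclic} if $(\Alt^s\Q_C)_z=0$ for all $s\ge2$ and all $z\in C$.
\end{defn}

\begin{lem}\label{span}
Let $C\subset V$ be a closed cone, $z\in C$ and $s\ge2$. Suppose that each element of $B_s(C,z)$ spans a subspace of dimension at most $m$, and that $C\cap W$ is acyclic for every subspace $W$ with $\dim W\le m$. Then $(\Alt^s\Q_C)_z=0$.
\end{lem}

\begin{pf}
Let $B^W\subset B_s(C,z)$ be the set of configurations whose span is exactly $W$; it is empty unless $z\in W$. Stratify $B_s(C,z)$ by the dimension $t$ of the span. The $t$-th stratum has an $S_s$-invariant map to $\Gr(t,V)$ with fibers $B^W$. By the Leray spectral sequence it suffices to show that $H^*_c(B^W)^{\sgn}=0$ whenever $z\in W$ and $\dim W\le m$.

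We argue by induction on $\dim W$. The set $B^W$ is open in $B_s(C\cap W,z)$, and the latter has no alternating cohomology because $C\cap W$ is acyclic. The complement consists of the configurations spanning proper subspaces of $W$. By the inductive hypothesis and the same stratification, it has no alternating cohomology either. The long exact sequence completes the proof.
\end{pf}

\begin{lem}\label{joined}
Let $C'$ and $C''$ be acyclic cones such that $C'\cap C''=\langle C'\rangle\cap\langle C''\rangle$. Then $C=C'\cup C''$ is acyclic.
\end{lem}

\begin{pf}
Let $U$ be the linear space $C'\cap C''$ and set $D:=C''\setminus U=C\setminus C'$. We claim that
\begin{equation}\label{relative}
(\Alt^a\Q_D)|_U=0\qquad\hbox{for all } a\ge1.
\end{equation}
This is clear for $a=1$. For $a\ge2$, applying (\ref{linear}) and (\ref{binomial}) to $\Q_D\to\Q_{C''}\to\Q_U$ gives a triangle
\[
\Alt^a\Q_D\ \to\ \Alt^a\Q_{C''}\ \to\ \Alt^{a-1}\Q_D*\Q_U .
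\]
The second term vanishes on $U$ because $C''$ is acyclic. The third vanishes on $U$ by induction on $a$. This proves (\ref{relative}).

Now let $z\in C'$ and $s\ge2$, and apply (\ref{binomial}) to $\Q_D\to\Q_C\to\Q_{C'}$. The stalk at $z$ of $\Alt^a\Q_D*\Alt^{s-a}\Q_{C'}$ is the cohomology with compact supports of a complex of sheaves on $V$ whose stalk at $w$ is
\[
(\Alt^a\Q_D)_w\otimes(\Alt^{s-a}\Q_{C'})_{z-w}.
\]
This is zero unless $w\in\langle C''\rangle$ and $z-w\in\langle C'\rangle$, in which case $w\in U$. So the terms with $a\ge1$ vanish at $z$ by (\ref{relative}), and the term with $a=0$ vanishes because $C'$ is acyclic. The case $z\in C''$ is symmetric.
\end{pf}

\begin{prop}\label{smallacyclic}
The cone over a small algebraic set is acyclic.
\end{prop}

\begin{pf}
Let $Y$ be small and $C=\hat Y$. We may assume that $C$ spans $V$, and we use induction on $\dim V=m+1$. By Theorem~\ref{eghp} and repeated use of Lemma~\ref{joined}, it is enough to treat a variety of minimal degree. Linear spaces are acyclic by (\ref{linear}). If $C=C'\times U$ with $U\ne0$ linear, then
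\[
B_s(C,(z',u))=B_s(C',z')\times B_s(U,u),
\]
and the assertion follows from that for $C'$. We may therefore assume that $Y$ is a smooth quadric, a smooth scroll or the Veronese surface, and that $m\ge2$.

Linear sections of $Y$ are small. Hence the inductive hypothesis and Lemma~\ref{span} give
\begin{equation}\label{start}
(\Alt^s\Q_C)|_C=0\qquad\hbox{for } 2\le s\le m.
\end{equation}

To treat larger $s$, let $\nu\colon\tilde C\to C$ be the blow-up of the origin, so that $\tilde C$ is a line bundle over $Y$. By the decomposition theorem \cite[6.2.5]{bbd},
\[
R\nu_*\Q_{\tilde C}\ \cong\ F\oplus T,
\]
where $T$ is supported at the origin and $F$ is the intersection complex of $C$, shifted so as to agree with $\Q_C$ away from the origin. The stalk $F_0$ is the primitive cohomology of $Y$. It lies in even degrees and has dimension $\mu\le2$. The stalk $T_0$ has dimension $\chi(Y)-\mu$.

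We wish to apply Lemma~\ref{fourier} to $F$. Given $\xi\in V^*$, let $Y_\xi\subset Y$ be its zero set. The fiber of $\{\operatorname{Re}\xi\le0\}\subset\tilde C$ over a point of $Y_\xi$ is a complex line. Over any other point it is a closed half-plane, which has no cohomology with compact supports. Consequently
\[
F^\wedge_\xi\oplus T_0\ \cong\ H^{*-2}(Y_\xi).
\]
In every case $Y_\xi$ is paved by affine spaces. This is clear for $\xi=0$, for quadrics and for plane conics. A hyperplane section of a scroll is the union of a projective bundle over $\CP^1$, possibly empty, and finitely many fibers, each of which adds one affine cell. So $F^\wedge_\xi$ lies in even degrees, and
\[
\dim F^\wedge_\xi=\chi(Y_\xi)-\chi(Y)+\mu=\mu-\chi(Y\setminus Y_\xi).
\]
If $\xi=0$, or if $Y$ is a quadric or the Veronese surface, then $\chi(Y\setminus Y_\xi)\ge0$. If $Y$ is a scroll of type $(a_1,\dots,a_d)$ and $\xi\neq0$, then $Y\setminus Y_\xi$ is an affine bundle over the complement of at most $\max a_i\le m$ points in $\CP^1$, so $\chi(Y\setminus Y_\xi)\ge2-m$. In all cases $\dim F^\wedge_\xi\le m$, and therefore
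\[
\Alt^sF=0\qquad\hbox{for } s>m.
\]

If $\mu=1$, then $F=\Q_C$ and we are done. If $\mu=2$, there is a triangle $\Q_C\to F\to\Q_{\{0\}}[-e]$ with $e$ even. By (\ref{linear}) and (\ref{binomial}) it yields a triangle
\[
\Alt^s\Q_C\ \to\ \Alt^sF\ \to\ (\Alt^{s-1}\Q_C)[-e].
\]
Hence, for $s>m$, the complex $\Alt^s\Q_C$ is a shift of $\Alt^{s-1}\Q_C$. As $m\geq2$, the vanishing (\ref{start}) extends to all $s\ge2$.
\end{pf}

\begin{proof}[Proof of Theorem~\ref{acyclic}]
Let $2\le s\le p+2$. A homogeneous configuration of $s$ vectors spans a subspace of dimension at most $p+1$. By Proposition~\ref{smallacyclic}, $\hat X\cap W$ is acyclic whenever $\dim W\le p+1$. Lemma~\ref{span} then gives $(\Alt^s\Q_{\hat X})_0=0$. On the other hand, the triangle $\Q_L\to\Q_{\hat X}\to\Q_{\{0\}}$ induces
\[
\Alt^s\Q_L\ \to\ \Alt^s\Q_{\hat X}\ \to\ \Alt^{s-1}\Q_L .
\]
Since $(\Q_L)_0=0$, it follows by induction that $(\Alt^s\Q_L)_0=0$ for $1\le s\le p+2$.
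\end{proof}

\section{Extension of Barth's Theorem}

Our main result is most naturally stated in terms of secant varieties. Let $\Sigma_r(X)\subset\CP^N$ be the closure of the union of the linear spaces spanned by $r$ points of $X$, and put
\begin{equation}\label{delta}
\delta_r:=r(n+1)-1-\dim\Sigma_r(X)\ \ge\ r(n+1)-(N+1).
\end{equation}
This is the dimension of a general non-empty fiber of $\sigma\colon\hat X^r\to V$.

We begin with a Lefschetz theorem which needs no hypothesis on the embedding. Let $\iota\colon L\to V$ be the inclusion and $K:=R\iota_*\Q_L$. This complex is supported on $\hat X$, it equals the constant sheaf on $L$, and its stalk at the origin has cohomology $M$. Let
\[
Z_r:=B_r(\hat X,0),\qquad G:=K^{\boxtimes r}|_{Z_r}.
\]

\begin{lem}\label{artin}
We have $H^i_c(Z_r,G)=0$ for $i<\delta_r$.
\end{lem}

\begin{pf}
We use the perverse $t$-structure. Since $L^r$ is smooth of dimension $r(n+1)$, and the direct image under a locally closed embedding is left $t$-exact, $K^{\boxtimes r}$ lies in ${}^pD^{\ge r(n+1)}$. Choose a linear subspace $E\subset V$ of codimension $\dim\Sigma_r(X)+1$ which meets the cone over $\Sigma_r(X)$ only at the origin. Then $\hat X^r\cap\sigma^{-1}(E)=Z_r$. Restriction to a hyperplane takes ${}^pD^{\ge a}$ to ${}^pD^{\ge a-1}$ \cite[4.1.10]{bbd}, so $G\in{}^pD^{\ge\delta_r}$. As $Z_r$ is affine, the lemma follows from Artin's vanishing theorem \cite[4.1.2]{bbd}.
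\end{pf}

\begin{thm}\label{main}
Let $X\subset\CP^N$ be a smooth $p$-small variety of dimension $n$, for instance one with property $N_{2,p}$. Then $\Lambda^{p+2}M$ vanishes in all degrees less than $\delta_{p+2}$. In particular, it vanishes in all degrees less than $(p+2)(n+1)-(N+1)$.
\end{thm}

\begin{pf}
Let $r=p+2$, and stratify $Z_r$ by the number $s$ of non-zero vectors in a configuration. The $s$-th stratum $Z_{r,s}$ is a disjoint union of $\binom rs$ copies of $B_s$. On each of them $G$ is the constant complex $K_0^{\otimes(r-s)}$. Thus, as a representation of $S_r$,
\begin{equation}\label{strata}
H^*_c(Z_{r,s},G)\ \cong\ \operatorname{Ind}_{S_s\times S_{r-s}}^{S_r}\bigl(H^*_c(B_s)\otimes M^{\otimes(r-s)}\bigr).
\end{equation}
Its sign part is $H^*_c(B_s)^{\sgn}\otimes\Lambda^{r-s}M$, and by Theorem~\ref{acyclic} this is zero for $1\le s\le r$. Only the origin remains, so
\[
H^*_c(Z_r,G)^{\sgn}\ \cong\ \Lambda^rM .
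\]
The result now follows from Lemma~\ref{artin}.
\end{pf}

For $p=0$ the theorem says that $M^j=0$ for $0<j\le2n-N$, which by (\ref{primitive}) is Barth's theorem. We record some of its consequences for larger $p$.

\begin{cor}\label{consequences}
Let $X\subset\CP^N$ be a smooth $p$-small variety of dimension $n$.
\begin{enumerate}
\item If $j$ is odd and $(p+1)(j-1)<(p+2)n-N$, then $H^j(X)=0$. In particular, if $X$ is irregular then $N\ge(p+2)n$.
\item If $N<(p+2)n-p-1$, then $b_2(X)\le p+1$.
\item Suppose $p=1$, $j\le n$ and $2j\le3n-N+1$. Then the primitive cohomology of $X$ in degrees $1,\dots,j$ has total dimension at most one. In particular, $h^{s,t}(X)=0$ for $s\ne t$ and $s+t\le j$.
\end{enumerate}
\end{cor}

\begin{pf}
By Theorem~\ref{main}, $\Lambda^{p+1}M^+$ vanishes in degrees less than $(p+2)n+p+1-N$. A non-zero class of odd degree $i$ has a non-zero $(p+1)$-st symmetric power, of degree $(p+1)i$. Together with the Lefschetz decomposition this proves the first assertion. If $b_2(X)\ge p+2$, then $\Lambda^{p+1}M^2\ne0$ lies in degree $2(p+1)$, and this proves the second. For the third, two independent classes of positive degree at most $j$ would give a non-zero element of $\Lambda^2M^+$ of degree at most $2j$. The statement on Hodge numbers follows by Hodge symmetry.
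\end{pf}

We close the section with two families of examples, which show that these bounds cannot be improved.

\medskip
\noindent{\bf Example.} Take $p=1$. For the Segre variety $\CP^a\times\CP^b$ with $a,b\ge2$, the first classes of $M^+$ have degrees $2$ and $4$, and the dimension of the variety of matrices of rank three gives $\delta_3=6$. For $\Gr(2,m)$ with $m\ge6$ they have degrees $4$ and $8$, and $\delta_3=12$. In both cases $\Lambda^3M$ is non-zero in degree exactly $\delta_3$. Each of the following varieties is cut out by quadrics and has two primitive classes of positive degree. Their degrees add up to $3n+2-N$, so the second bound in Theorem~\ref{main} is attained as well.
\[
\begin{array}{l|c|c|c|c}
X & n & N & \hbox{degrees} & 3n+2-N\\ \hline
\CP^1\times\CP^1\times\CP^1 & 3 & 7 & 2,\ 2 & 4\\
\CP^2\times\CP^2 & 4 & 8 & 2,\ 4 & 6\\
\Gr(2,6) & 8 & 14 & 4,\ 8 & 12\\
\Gr(3,6) & 9 & 19 & 4,\ 6 & 10\\
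\mathrm{OG}(6,12) & 15 & 31 & 6,\ 10 & 16\\
E_6/P_1 & 16 & 26 & 8,\ 16 & 24\\
E_7/P_7 & 27 & 55 & 10,\ 18 & 28
\end{array}
\]

\medskip
\noindent{\bf Example.} Let $n$ and $p$ be arbitrary, and let $\mathcal E$ be a stable bundle of rank $n$ and degree $(p+2)n+1$ on an elliptic curve. For every effective divisor $D$ of degree at most $p+2$, the bundle $\mathcal E(-D)$ is stable of positive degree, so $H^1(\mathcal E(-D))=0$. Hence $X=\CP(\mathcal E)$ is embedded as a scroll in $\CP^{(p+2)n}$, and any $p+2$ of its fibers are linearly independent. A linear space of dimension at most $p$ therefore meets at most $p+1$ fibers. Its intersection with $X$ is a union of independent linear spaces, which is small. Thus $X$ is $p$-small and irregular, and $N=(p+2)n$.

\section{Dual Defect Varieties}

For a variety cut out by quadrics, Theorem~\ref{main} leaves room for one primitive class of low degree. Such a class does exist on $\CP^1\times\CP^{n-1}\subset\CP^{2n-1}$, which has dual defect $n-2$. In this section we show that it can only exist when the tangent hyperplanes of $X$ are similarly degenerate. We then apply Theorem~\ref{main} to dual defect varieties.

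Let $\NN\subset X\times\CP(V^*)$ be the conormal variety, consisting of the pairs $(x,\xi)$ such that $\xi$ contains the projective tangent space $T_xX$. It is smooth of dimension $N-1$, and its image in $\CP(V^*)$ is $X^*$.

\begin{defn}
The \emph{stratified dual defect} of $X$ is the defect of semismallness of $\NN\to X^*$, that is,
\[
\df^+(X):=\dim(\NN\times_{X^*}\NN)-\dim\NN .
\]
\end{defn}

The fiber of $\NN\to X^*$ over $\xi$ is the singular locus of the corresponding hyperplane section, and a general fiber has dimension $\df(X)$. Therefore $\df^+(X)$ lies between $\df(X)$ and the largest dimension of a fiber.

We will say that $X$ \emph{has no trisecants} if every line not contained in $X$ meets it in a scheme of length at most two. This holds whenever $X$ is cut out set-theoretically by quadrics, and it implies that $X$ is $1$-small.

\begin{thm}\label{second}
Let $X\subsetneq\CP^N$ be a smooth variety of dimension $n$ with no trisecants. Then $H^j(\CP^N)\to H^j(X)$ is an isomorphism whenever
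\[
2j\ \le\ 3n-N-\max(\df^+(X),1).
\]
\end{thm}

We will estimate the cohomology of $B_3$ in two ways. The first estimate comes from the conormal variety. It relies on passing to an affine bundle, as in the usual proof of the Lefschetz theorem for ample vector bundles \cite[\S7.1]{laz}.

\begin{lem}\label{incidence}
Suppose $X$ has no trisecants and $i\le3n-N-\df^+(X)$. Then
\[
\dim H_c^{i+2}(B_3)\ \ge\ \dim(M\otimes M)^i+\dim M^i .
\]
\end{lem}

\begin{pf}
Let $U:=\{(x,z)\in X\times X: z\notin T_xX\}$ and
\[
\tilde U:=\{(x,\xi,z)\in\NN\times X:\ z\notin\xi\}.
\]
The projection $\tilde U\to U$ is a bundle of affine spaces, so $H^*(U)\cong H^*(\tilde U)$. The projection $\pi$ from $\tilde U$ to the affine variety $\{(\xi,z)\in\CP(V^*)\times X: z\notin\xi\}$ is proper. Set $d:=N-1+n+\df^+(X)$. By the definition of $\df^+(X)$, the locus over which the fibers of $\pi$ have dimension at least $t$ has dimension at most $d-2t$. So $R^q\pi_*\Q$ is supported in dimension at most $d-q$. Artin's theorem and the Leray spectral sequence now give $H^q(U)=0$ for $q>d$. Since $U$ is smooth of dimension $2n$, Poincar\'e duality shows that
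\[
H^q_c(U)=0\qquad\hbox{for } q\le 3n-N-\df^+(X).
\]
The preimage $\hat U\subset L\times L$ of $U$ is a principal $(\C^*)^2$-bundle over $U$, and hence $H^{i+2}_c(\hat U)=0$.

Let $\Delta\subset L\times L$ be the diagonal. We claim that $(b_1,b_2,b_3)\mapsto(b_1,-b_3)$ identifies $B_3$ with the complement of $\hat U$ in $(L\times L)\setminus\Delta$. Indeed, three non-zero vectors of $\hat X$ adding up to zero are either all proportional, or define three distinct points on a line, which must then lie in $X$. In both cases $[b_3]\in T_{[b_1]}X$. Conversely, let $b\ne z$ be vectors of $L$ with $[z]\in T_{[b]}X$. Either they are proportional, or the line joining $[b]$ and $[z]$ meets $X$ in length at least three and so lies in $X$. In both cases $z-b\in L$, which proves the claim.

It follows that $H_c^{i+2}((L\times L)\setminus\Delta)$ injects into $H_c^{i+2}(B_3)$. The restriction $H^*_c(L\times L)\to H^*_c(\Delta)$ is the cup product on $H^*_c(L)$, which is zero. Therefore
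\[
H_c^{i+2}((L\times L)\setminus\Delta)\ \cong\ H_c^{i+2}(L\times L)\oplus H_c^{i+1}(L)\ \cong\ (M\otimes M)^i\oplus M^i .\qedhere
\]
\end{pf}

\begin{proof}[Proof of Theorem~\ref{second}]
The degrees $j$ in the statement are less than $n$. By (\ref{primitive}) it is enough to show that $M^+$ vanishes in those degrees. Suppose not, and let $a$ be the lowest degree occurring in $M^+$. Then
\begin{equation}\label{range}
2a\le3n-N-\df^+(X)\qquad\hbox{and}\qquad 2a+2<3n+2-N\le\delta_3 .
\end{equation}
Write $m_j:=\dim M^j$. We have
\[
\dim(M^{\otimes2})^{2a}=m_a^2+2m_{2a},\qquad \dim(M^{\otimes3})^{2a}=3m_a^2+3m_{2a},
\]
and Lemma~\ref{incidence} gives
\begin{equation}\label{lower}
\dim H_c^{2a+2}(B_3)\ \ge\ m_a^2+3m_{2a}.
\end{equation}

For the second estimate we use the complex $G$ on $Z_3$. Let $Z':=Z_3\setminus B_3$. It is the union of three copies of $\hat X$ meeting at the origin, one of which is $\{(b,-b,0)\}$. By Lemma~\ref{artin} and (\ref{range}) we have $H_c^{2a+2}(Z_3,G)=0$, so the connecting map
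\begin{equation}\label{onto}
H_c^{2a+1}(Z',G)\ \longrightarrow\ H_c^{2a+2}(B_3)
\end{equation}
is surjective. Removing the origin from $Z'$ and using (\ref{strata}), we get an exact sequence
\begin{equation}\label{les}
(M^{\otimes3})^i\ \xrightarrow{\ \partial_i\ }\ \bigl((M^{\otimes2})^i\bigr)^{\oplus3}\ \to\ H_c^{i+1}(Z',G)\ \to\ \ker\partial_{i+1}\ \to\ 0.
\end{equation}
On each of the three cones, $\partial$ is the restriction from the stalk at the vertex to the cohomology of the punctured cone. Since $-1$ acts trivially on $M$, the three components of $\partial$ are, up to sign, the maps which multiply two of the three tensor factors.

We claim that $\partial_{2a}$ and $\partial_{2a+1}$ are injective. By Theorem~\ref{main} and (\ref{range}), $\Lambda^2M^+$ vanishes in degrees $2a$ and $2a+1$. In particular $a$ is even, so that $2a+1<3a$. An element of $M^{\otimes3}$ of degree $2a$ or $2a+1$ can therefore be written as
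\[
w=u_{12}+u_{13}+u_{23}+v_1+v_2+v_3,
\]
where $u_{kl}\in M^+\otimes M^+$ is placed in the factors $k$ and $l$, and $v_k\in M^+$ is placed in the factor $k$. Suppose $\partial w=0$. The components in $M^+\otimes M^+$ of the three products give
\[
u_{13}+u_{23}=0,\qquad u_{12}+u_{13}=0,\qquad u_{12}+\tau u_{23}=0,
\]
where $\tau$ is the graded transposition. Hence $\tau u_{12}=-u_{12}$, that is, $u_{12}\in\Lambda^2M^+$. So all the $u_{kl}$ vanish. The components in $\Q\otimes M^+$ then show that all the $v_k$ vanish, and the claim is proved.

Taking $i=2a$ in (\ref{les}) we obtain
\[
\dim H_c^{2a+1}(Z',G)=3(m_a^2+2m_{2a})-(3m_a^2+3m_{2a})=3m_{2a}.
\]
Together with (\ref{lower}) and (\ref{onto}) this gives $m_a=0$, a contradiction.
\end{proof}

The case $j=2$ reads as follows.

\begin{cor}\label{picard}
Let $X\subset\CP^N$ be a smooth $n$-fold cut out by quadrics, with $N\le3n-5$. Then either $b_2(X)=1$ or $\df^+(X)\ge3n-N-3$. In the second case some hyperplane is tangent to $X$ along a subvariety of dimension at least $3n-N-3$.
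\end{cor}

\noindent{\bf Example.} Let $a$ be the lowest degree of $M^+$. When $\df^+(X)\ge1$, Theorem~\ref{second} says that $2a\ge3n-N-\df^+(X)+1$. Equality holds for each of the varieties below.
\[
\begin{array}{l|c|c|c|c}
X & n & N & \df^+(X) & a\\ \hline
\CP^1\times\CP^{n-1},\ n\ge3 & n & 2n-1 & n-2 & 2\\
\Gr(2,5) & 6 & 9 & 2 & 4\\
\mathrm{OG}(5,10) & 10 & 15 & 4 & 6\\
\hbox{Severi varieties} & 4,\,8,\,16 & 3n/2+2 & n/2-1 & n/2
\end{array}
\]
In the first three rows $X^*$ is homogeneous, so $\df^+(X)=\df(X)$. The first row is the dual defect toric variety ${\rm Cay}([1],\dots,[1])$ of \cite{dirocco,cc}. For the Severi varieties $\CP^2\times\CP^2$, $\Gr(2,6)$ and $E_6/P_1$, the positive-dimensional fibers of the conormal map form an $n$-dimensional family of quadrics of dimension $n/2$.

\medskip

We turn finally to dual defect varieties with $b_2=1$. Their Betti numbers satisfy a periodicity, which Biran and Jerby proved by symplectic methods.

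\begin{thm}[{\cite[Corollary B]{bj}}]\label{periodic}
Let $X$ be a smooth $n$-fold with $b_2(X)=1$ and dual defect $k>0$. Then the sum $\sum_{t\in\Z}b_{j+t(n+k+2)}(X)$ depends only on the parity of $j$.
\end{thm}

Fedorov \cite{fedorov} combined this with the Barth--Larsen theorem to compute the Euler characteristic of such a variety when $N<3n/2$. With Theorem~\ref{main} in place of the Barth--Larsen theorem we reach beyond $N=2n$.

\begin{thm}\label{betti}
Let $X\subset\CP^N$ be a smooth nonlinear $n$-fold with no trisecants, $b_2(X)=1$ and dual defect $k>0$. If $N\le2n+k+1$, then the Poincar\'e polynomial of the primitive cohomology of $X$ is
\[
1+t^{\,n-k}\qquad\hbox{or}\qquad 1+t^{(n-k)/2}+t^{\,n-k}.
\]
The second case can occur only if $4$ divides $n-k$ and $2N\ge3(n+k)+4$.
\end{thm}

\begin{pf}
Let $0\le j\le n$. By Poincar\'e duality, the sums in Theorem~\ref{periodic} for $j$ and $j-2$ are $b_j+b_{n-k-2-j}$ and $b_{j-2}+b_{n-k-j}$. Their equality and (\ref{primitive}) give
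\[
m_j=m_{n-k-j}\qquad(0\le j\le n),
\]
where $m_j=\dim M^j$. In particular $m_{n-k}=1$, and $m_j=0$ for $n-k<j\le n$.

The hypothesis on $N$ says that $n-k<3n+2-N$. By Theorem~\ref{main}, $\Lambda^2M^+$ vanishes in degree $n-k$. Suppose that $m_j\ne0$ for some $0<j<n-k$. Then $m_{n-k-j}\ne0$ as well, and the vanishing forces $j=(n-k)/2$, $j$ even, and $m_j=1$. In that case $\Lambda^2M^+$ is non-zero in degree $3(n-k)/2$. Applying Theorem~\ref{main} again we get $3(n-k)/2\ge3n+2-N$, which is the stated inequality.
\end{pf}

Both cases of Theorem~\ref{betti} occur. The first is realized by $\Gr(2,5)$ and the spinor tenfold. The second is realized by $\Gr(2,7)\subset\CP^{20}$, which has $n=10$, $k=2$ and $2N=3(n+k)+4$. We expect that these three varieties and their dual defect linear sections are the only ones satisfying the hypotheses of the theorem, but we do not have a proof.

\end{document}
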